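\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\spinc}{\mathrm{Spin}^c}
\DeclareMathOperator{\Int}{int}

\title{Liouville structures on open 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every open oriented 4-manifold is homeomorphic to a Liouville manifold. It follows that every closed oriented 4-manifold becomes homeomorphic to a symplectic manifold after connected sum with a simply connected one.
\end{abstract}

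\maketitle

\section{Introduction}
A basic problem about the convex symplectic, or \emph{Liouville}, manifolds of Eliashberg and Gromov, \cite{EG} is to decide what restrictions convexity places on their topology. For homeomorphism types of open oriented 4-manifolds the known picture is the following:
\[ \{\text{Stein}\} \subsetneq \{\text{Liouville}\} \subset \{\text{Exact symplectic}\} = \{\text{All}\}. \]
The equality combines Quinn's smoothing theorem with Gromov's $h$-principle. The first class was determined by Gompf, \cite{Go3}, building on work of Eliashberg, \cite{Eli2}: it consists of the interiors of handlebodies without handles of index greater than two. McDuff, \cite{McD} showed that the first inclusion is strict, by finding Liouville domains of the form $M\times[0,1]$. Further examples of this form come from Anosov flows (\c{}cf.\ \cite{Gei}, \cite{Mit}, \cite{Hoz}) and from taut foliations (\cite{Mas}), and one may attach Weinstein handles to any of them. The 3-handles of such domains are those that were already present in the product. To our knowledge there has been no way of adding further ones in a prescribed position. In particular, the symplectic cobordisms with 3-handles found by Gay, \cite{Gay} and by Eliashberg and Murphy, \cite{EM} start from non-fillable contact manifolds. Our main result is that the second inclusion is an equality.

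\begin{thm}\label{main}
Every open oriented topological 4-manifold is orientation-preservingly homeomorphic to a Liouville manifold.
\end{thm}

\noindent Already for $S^3\times\R$ one can neither ask for a diffeomorphism nor for a structure of finite type (Remark \ref{sharp}). The theorem nevertheless has consequences for compact manifolds. Every compact oriented 4-manifold with boundary embeds topologically in an exact filling (Corollary \ref{embed}), and by capping off we obtain the following.

\begin{cor}\label{closed}
For every closed oriented topological 4-manifold $N$ there is a closed simply connected 4-manifold $Q$ such that $N\#Q$ is homeomorphic to a symplectic manifold. If $N$ is smooth, one can take $Q=a\CP^2\#b\overline{\CP}{}^2$.
\end{cor}

\noindent This strengthens Gompf's realisation of all finitely presented groups by symplectic 4-manifolds, \cite{Go1}. It also yields a map of degree one from a symplectic manifold to $N$ that is an isomorphism on fundamental groups. Maps of positive degree were found in all even dimensions by Fine and Panov, \cite{FP}.

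The starting point is an idea of Bowden, \cite{Bow}. He pulled back the Liouville structure on $PSL(2,\R)/\Gamma\times[0,1]$ under fibrewise coverings and attached 1-handles, so as to obtain exact fillings of contact manifolds that have no Stein fillings. We pull back the same structure to a circle bundle of Euler number $\pm1$. The complement of a fibre in this bundle can be substituted for the binding of any open book, and the substitution can be carried out inside a 4-dimensional thickening. With the help of 1-handles this allows us to extend a Liouville domain along a small modification of an arbitrary hypersurface (Proposition \ref{wall}). Such a \emph{wall} is not a 3-handle, but it blocks arcs just as a 3-handle does. In combination with Gompf's treatment of 2-handles this suffices for an engulfing argument.

\subsection*{Conventions:}
Manifolds are oriented and contact structures are positive and cooriented. The manifolds in Theorem \ref{main} and its corollaries are connected, but Liouville domains and their boundaries need not be. A Liouville domain is a compact exact symplectic manifold $(W,d\lambda)$ whose Liouville field points out of the boundary. A Liouville manifold has a complete Liouville field and is exhausted by Liouville domains. A subset of a manifold is \emph{bounded} if its closure is compact.

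\section{Handles of Index at most Two}
Let $V$ be a connected open topological 4-manifold. We shall need to control the Chern class, which we do by means of $\spinc$-structures. These depend only on the underlying topological manifold (cf.\ \cite{Go2}), and they exist on every oriented 4-manifold (\cite{GS}, Section 5.7). Fix one on $V$ and call it $\s$.

An \emph{admissible domain} is a compact 4-dimensional submanifold $W\subset V$, possibly empty, with bicollared boundary, together with a smooth structure and a 1-form making it a Liouville domain. We require that these induce the given orientation and the structure $\s|_W$, and that $V\setminus W$ has no bounded component. Another admissible domain \emph{extends} $W$ if it contains $W$ in its interior and induces the given smooth structure and 1-form there.

By Quinn's theorem a connected non-compact 4-manifold can be smoothed relative to its boundary (\cite{FQ}, Section 8.2). So the smooth structure of an admissible domain always extends to $V$. We will choose such an extension afresh whenever the domain is enlarged.

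\begin{thm}[\cite{Go3}, Theorem 3.1]\label{Gompf}
Let $A$ be obtained from a 4-dimensional Liouville domain $W$ by attaching a collar and finitely many smooth handles of index at most two. Let $\mathfrak t$ be a $\spinc$-structure on $A$ extending that of $W$. Then there is a Liouville manifold $\widehat A\supset W$ and a homeomorphism $\widehat A\to\Int A$, equal to the identity on $W$, which preserves orientations and takes the $\spinc$-structure of $\widehat A$ to $\mathfrak t$.
\end{thm}

Gompf states this for $W=\emptyset$. We recall his construction, which is local near the attaching circles and so applies unchanged. The handles of index 0 and 1 are attached as Weinstein handles, over which the $\spinc$-structure extends uniquely. The attaching circles of the 2-handles are then made Legendrian. Replacing a 2-handle by a kinky handle with $n$ positive double points amounts to adding $n$ 1-handles and altering the attaching circle locally. This raises the contact framing by $2n$ and preserves the rotation number. For large $n$ one can then add zigzags to achieve both the Weinstein framing and the rotation number prescribed by $\mathfrak t$. The double points determine new framed circles, to which kinky handles are attached in the same way, and so on, with a collar of length one after each stage. In the end each 2-handle has been replaced by a Casson handle. By Freedman, \cite{Fr} this does not change the homeomorphism type of the interior.

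\begin{cor}\label{two}
Let $W\subset V$ be admissible and extend its smooth structure to $V$. Let $A\subset V$ be obtained from $W$ as in Theorem \ref{Gompf}, and suppose that $V\setminus A$ has no bounded component. Then every compact subset of $\Int A$ lies in the interior of an admissible domain $W'\subset\Int A$ that extends $W$.
\end{cor}
\begin{proof}
Take $\mathfrak t=\s|_A$ and let $W'$ be a large Liouville domain in $\widehat A$. A bounded component of $V\setminus W'$ cannot meet $V\setminus\Int A$. Its closure would thus be a compact exact symplectic manifold with concave boundary, which contradicts Stokes' theorem.
\end{proof}

\section{Open Books and $PSL(2,\R)$-structures}
We consider pairs of 1-forms on a closed 3-manifold $M$ that satisfy
\begin{equation}\label{pair}
\alpha\wedge d\alpha=0,\qquad \alpha\wedge d\beta>0,\qquad \alpha\wedge d\beta+\beta\wedge d\alpha>0.
\end{equation}
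Pairs of this kind appear in the work of Mitsumatsu, \cite{Mit} and Massoni, \cite{Mas}. On $M\times\R$, with coordinate $p$ on the second factor, set $\lambda=\beta+p\alpha$. Then $(d\lambda)^2=2\,dp\wedge\alpha\wedge d\beta$, so $d\lambda$ is symplectic. Restricting $\lambda\wedge d\lambda$ to $M\times\{p\}$, we see that the Liouville field $Z$ satisfies
\begin{equation}\label{convex}
dp(Z)\;\alpha\wedge d\beta=\beta\wedge d\beta+p\,(\alpha\wedge d\beta+\beta\wedge d\alpha).
\end{equation}
Hence $M\times[-R,R]$ is a Liouville domain for large $R$.

\begin{ex}[\cite{Gei}, \cite{Mit}, \cite{Bow}]\label{psl}
The group $PSL(2,\R)$ has a left-invariant coframe with
\[ dh^*=k^*\wedge l^*,\qquad dl^*=h^*\wedge k^*,\qquad dk^*=h^*\wedge l^*, \]
where the vector field $k$ of the dual frame generates the rotation subgroup. For $\alpha=h^*+k^*$ and $\beta=k^*$ one finds $\alpha\wedge d\alpha=0$ and $\alpha\wedge d\beta=\beta\wedge d\alpha=h^*\wedge l^*\wedge k^*$. These forms descend to the unit tangent bundle of a hyperbolic surface of genus two. Pulling back to a fibrewise double cover, we obtain a pair satisfying \eqref{pair} on a circle bundle $M_1$ of Euler number $\pm1$. The plane field $\ker\alpha$ is trivial as a bundle and is transverse to the fibres.

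The exterior of a fibre $f\subset M_1$ is $E=\Sigma\times S^1$, where $\Sigma$ has genus two and one boundary component. Since the Euler number is $\pm1$, the curve $\partial\Sigma\times\{pt\}$ is a longitude of $f$. This is the reason for passing to the cover.
\end{ex}

We now put $E$ in place of the binding of an open book. At the level of foliations this use of flat circle bundles is classical (cf.\ \cite{Woo}).

\begin{prop}\label{book}
Let $T$ be the exterior of the connected binding $B$ of an open book, with fibration $\theta\colon T\to\R/5\Z$. Let $(F',\beta_F)$ be a connected 2-dimensional Liouville domain with connected boundary. Suppose that $F'\times[-2,2]$ is embedded in $\Int T$, so that $\theta$ is the second coordinate and $F'$ is oriented like the pages. Then there is a closed manifold $M=T\cup E$, in which $\partial\Sigma\times\{pt\}$ is glued to a meridian of $B$, and a pair on $M$ satisfying \eqref{pair} such that
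\begin{enumerate}
\item $\alpha=d\theta$ on $T$ and $\beta=\beta_F$ on $F'\times[-2,2]$,
\item $\ker\alpha$ is trivial over $E$.
\end{enumerate}
\end{prop}
\begin{proof}
We begin with the pair of Example \ref{psl}. Choose a neighbourhood $D^2\times S^1$ of $f$ in which the discs $D^2\times\{\theta\}$ lie in leaves of $\ker\alpha$. By twisting the discs we arrange that $\{pt\}\times S^1$ is the longitude $\partial\Sigma\times\{pt\}$. Here $\alpha=e^u d\theta$ for some function $u$. After scaling $\alpha$ by a constant and reparametrising $\theta$, we may assume that $S^1=\R/5\Z$ and that $u$ vanishes along $f$.

Let $r$ be the radius in $D^2$, and let $\chi(r)\in[0,1]$ be a cut-off function equal to 1 near $r=0$. The form $\alpha'=e^{-\chi u}\alpha$ defines the same foliation, and
\[ e^{\chi u}(\alpha'\wedge d\beta+\beta\wedge d\alpha')=\alpha\wedge d\beta+(1-\chi)\,\beta\wedge d\alpha-u\,\beta\wedge d\chi\wedge\alpha. \]
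On the right the first term is positive and the second is non-negative. We have $u=O(r)$, and $r|\chi'(r)|$ is uniformly small if $\chi$ is a slowly varying function of $\log r$. For such $\chi$ the pair $(\alpha',\beta)$ satisfies \eqref{pair}. Thus, after shrinking $D^2$, we may assume that $\alpha=d\theta$ on $D^2\times S^1$.

Now replace $D^2\times S^1$ by $T$. We identify collars of their boundaries so as to preserve $\theta$ and the orientations of its fibres, and so that $\{pt\}\times S^1$ becomes a meridian of $B$. Extend $\alpha$ by $d\theta$. On $T$ condition \eqref{pair} then says only that $d\beta$ is positive on the pages.

We extend $\beta$ as in \cite{TW}. Its integral over each circle $\partial D^2\times\{\theta\}$ is positive. Scaling $\beta$ by a constant, we may assume that these integrals exceed $\int_{F'}d\beta_F$. The complement of $F'$ in a page is connected, because $\partial F'$ is connected. So each page has a positive area form with a primitive that takes the prescribed values near the boundary and, when $\theta\in[-2,2]$, on $F'\times\{\theta\}$. Extend this primitive to a 1-form on $T$ that has the prescribed values near $\partial T$ and on $F'\times[-2,2]$. Its differential is positive on all nearby pages. Combining finitely many such forms by a partition of unity in $\theta$ gives the required $\beta$.
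\end{proof}

\section{Attaching Walls}
We can now extend an admissible domain along a hypersurface.

\begin{prop}\label{wall}
Let $W\subset V$ be admissible and extend its smooth structure to $V$. Let $P\subset V\setminus\Int W$ be a smooth, compact, two-sided, properly embedded 3-manifold with tubular neighbourhood $P\times[-1,1]$. Suppose that $V\setminus(W\cup P)$ has no bounded component. Then $W$ extends to an admissible domain $W'$ such that no path in $(P\times[-1,1])\setminus W'$ joins $P\times\{-1\}$ to $P\times\{1\}$.
\end{prop}
\begin{proof}
The components of $P$ can be treated one at a time, so we assume that $P$ is connected. Write $(Y,\xi)$ for the contact boundary of $W$ and set $X=\partial P\subset Y$.

\smallskip
\noindent\emph{Step 1: Normalising $X$.}
If $X$ is empty, add to $W$ a Weinstein 0-handle of the form $D^3\times[-1,1]$ with $D^3\subset P$. If $X$ is disconnected, join its components by disjoint arcs in $P$ and add Weinstein 1-handles of the form $\nu\times[-1,1]$, where $\nu\subset P$ is a neighbourhood of such an arc. We replace $P$ by the part outside these handles. The hypotheses are preserved, so we may assume that $X$ is non-empty and connected.

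Perturb $X$ to be convex (\cite{Gir1}). If it has several dividing curves, join two of them by a Legendrian arc in $X\times[0,1)$ and tube $X$ along the boundary of a standard neighbourhood of this arc. This is the attachment of a contact 1-handle to one side of $X$, so the new surface is convex and has one dividing curve fewer. It bounds the frontier of the union of $P\times[-1,0]$ with a neighbourhood of the arc in $P\times(-1,1)$. This frontier is a connected hypersurface that cuts $P\times[-1,1]$ into two pieces, containing $P\times\{-1\}$ and $P\times\{1\}$ respectively. It therefore satisfies our hypotheses, and it is enough to prove the proposition with it in place of $P$.

We may thus assume that there is a single dividing curve. It cuts $X$ into connected surfaces $X_+$ and $X_-$. Since $e(\xi)$ is the restriction of $c_1(\s)$ and $X$ bounds in $V$, we have
\[ \chi(X_+)-\chi(X_-)=\langle c_1(\s),[X]\rangle=0. \]
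So $X_+$ and $X_-$ are copies of one surface $F$ with connected boundary.

\smallskip
\noindent\emph{Step 2: A model near $X$.}
Let $F'$ be $F$ with an outer collar. Choose a Weinstein structure $\beta_F$ on $F'$ with Liouville field $Z_F$, and a function $\rho\geq0$ such that $F=\{\rho\leq1\}$ and $d\rho(Z_F)>0$ wherever $\rho>0$. With $\theta$ as the second coordinate, consider the handlebody
\[ U=\{\rho+\theta^2\leq1\}\ \subset\ U'=F'\times[-2,2]. \]
On $U'\times\R$ the symplectic form $d\beta_F+dp\wedge d\theta$ has the primitives and Liouville fields
\begin{equation}\label{model}
\lambda_c=\beta_F+(1-c)\,p\,d\theta-c\,\theta\,dp,\qquad Z_c=Z_F+(1-c)\,p\,\partial_p+c\,\theta\,\partial_\theta.
\end{equation}
For $0<c\leq1$ the field $Z_c$ points out of $U\times\R$, so $\lambda_c$ is a contact form on $\partial U\times\R$. For $c=1$ this form is $\R$-invariant, and its dividing set $\{\theta=0\}$ cuts $\partial U$ into two copies of $F$. By Giroux's flexibility theorem, \cite{Gir1} there is therefore, after a small isotopy of $X$, a contact embedding
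\[ j\colon(\partial U\times\R,\ker\lambda_1)\longrightarrow(Y,\xi) \]
onto a tubular neighbourhood of $X$, with $j(\partial U\times\{0\})=X$.

We use $j$ to form the closed 3-manifold $M_0=P\cup U$, oriented by $d\theta\wedge d\beta_F$ on $U$. We regard $U'$ as a neighbourhood of $U$ in $M_0$.

\smallskip
\noindent\emph{Step 3: Choosing an open book.}
For any $R>0$, attaching $P\times[-R,R]$ to $W$ by means of $j$ gives a copy of a regular neighbourhood $W_P$ of $W\cup P$ in $V$. Near the attaching region the almost complex structure of the model \eqref{model} is the sum of the plane field $\ker d\theta\subset TU'$ and a complex line bundle trivialised by $\partial_p$. Any oriented plane field $\eta$ on $M_0$ that agrees with $\ker d\theta$ on $U'$ therefore extends the almost complex structure of $W$ over $W_P$. Such plane fields exist, since $U'$ retracts to a graph.

Two $\spinc$-structures on $W_P$ that agree on $W$ differ by the image of a class in $H^2(W_P,W)\cong H^2(M_0,U')$. Every such class occurs as the primary difference between $\eta$ and another plane field. We may thus choose $\eta$ so that it induces $\s|_{W_P}$.

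On $U'$ deform $\eta$ linearly to the contact structure $\ker(d\theta+\beta_F)$. By \cite{Eli1} the result is homotopic relative to $U'$ to a contact structure $\zeta$ on $M_0$. The surface $F'\times\{0\}$ is the ribbon of a Legendrian graph for $\zeta$. Including this graph in a contact cell decomposition, we obtain a supporting open book with $F'\times\{0\}$ in the interior of a page, and by enlarging the 1-skeleton we make its binding $B$ connected (\cite{Gir2}; see also \cite{Etn}, Section 4). The planes of $\zeta$ are nowhere negatively tangent to the pages, because there is a Reeb field positively transverse to both.

After a small isotopy of the open book, the surfaces $F'\times\{\theta\}$ lie in distinct pages for small $|\theta|$. The negative flow of the contact vector field $Z_F+\theta\partial_\theta$ pushes $U'$ into the union of these surfaces and takes level sets of $\theta$ into level sets. So after a contact isotopy of the open book, and in the notation of Proposition \ref{book}, we may assume that $U'\subset\Int T$ and that the fibration $\theta\colon T\to\R/5\Z$ extends the coordinate $\theta$. The oriented planes at a point that are not negatively tangent to the page form a contractible set. Hence, after a homotopy of $\eta$ relative to $U'$, we have
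\begin{equation}\label{eta}
\eta=\ker d\theta\quad\text{on }T.
\end{equation}

\smallskip
\noindent\emph{Step 4: The Liouville structure.}
Let $M=T\cup E$ and $(\alpha,\beta)$ be given by Proposition \ref{book}, and set $P'=M\setminus\Int U$. Fix $R$ so that $\lambda=\beta+p\alpha$ makes $M\times[-R,R]$ a Liouville domain.

Choose a function $g$ supported in $\Int U'$ with $g=\theta$ near $U$ and $\partial_\theta g\leq1$ everywhere. For instance, one can multiply a suitable function of $\theta$ by a cut-off function on $F'$. The forms $\lambda_c=\lambda-c\,d(pg)$ agree with those in \eqref{model} near $U\times\R$. Their Liouville fields satisfy
\[ dp(Z_c)=p\,(1-c\,\partial_\theta g) \]
on $U'\times\R$, and they equal $Z$ elsewhere. So for all $0<c<1$ the field $Z_c$ points out of
\[ H=P'\times[-R,R] \]
along $P'\times\{\pm R\}$, and into $H$ along $\partial U\times[-R,R]$.

The set $\partial U\times[-R,R]$ is compact and independent of $c$. For $c<1$ close to 1, Gray's argument therefore deforms the restriction of $j$ to this set into a contact embedding for $\ker\lambda_c$. After multiplying $\lambda_c$ by a large constant and adding a piece of the symplectisation of $Y$ to $W$, we may assume that this embedding preserves the contact forms. We glue $H$ to $W$ using the Liouville flows. At the corner the Liouville field points outwards along both faces, so rounding it gives a Liouville domain $W'=W\cup H$.

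\smallskip
\noindent\emph{Step 5: The embedding in $V$.}
The manifold $P'$ is obtained from $P$ by replacing a tubular neighbourhood $\nu B$ of the binding by $E=\Sigma\times S^1$. Since $\partial\Sigma\times\{pt\}$ is a meridian, the identification of boundaries extends to $\nu B\cong D^2\times S^1$. Embed $\Sigma$ in $D^2\times(-1,1)$ as the disc $D^2\times\{0\}$ with two small handles added, and take the product with $S^1$. This embeds $P'$ in $P\times(-1,1)$, so that it agrees with $P$ away from $\nu B$.

We identify $W'$ with a regular neighbourhood of $W\cup P'$ in $V$. The connected hypersurface $P'$ cuts $P\times[-1,1]$ into two pieces, containing $P\times\{-1\}$ and $P\times\{1\}$ respectively. This proves the assertion about paths. It also shows that every component of $V\setminus W'$ is unbounded.

It remains to compare $\s$ with the $\spinc$-structure of $W'$. On $H$ the latter is determined by the plane field $\ker\alpha$, as in Step 3. By \eqref{eta} and the choice of $\eta$, the two structures agree outside $E\times[-R,R]$. Their difference is therefore the image of a class
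\[ \delta\in H^2(E,\partial E)\cong H_1(E)=H_1(\Sigma)\oplus\Z. \]
Let $\gamma$ be a closed curve in $\Sigma$. Both Chern classes vanish on the torus $\gamma\times S^1$: one because $\ker\alpha$ is trivial over $E$, and the other because this torus is null-homologous in $\nu B\times(-1,1)\subset V$. So $2\delta$, and hence $\delta$, vanishes on all these tori. This means that $\delta$ is dual to a multiple of $\{pt\}\times S^1$. Up to sign this circle is homologous in $E$ to the boundary of a page, and there are pages disjoint from $U$. Thus $\delta$ maps to zero in
\[ H_1(P')\cong H^2(P',X)\cong H^2(W',W). \]
The two structures coincide, and $W'$ is admissible.
\end{proof}

\section{Engulfing and Closed Symplectic Manifolds}
Theorem \ref{main} will follow from the next proposition. Its proof borrows two devices from Stallings, namely binding ties (cf.\ \cite{Hem}, Chapter 7) and engulfing by moving a dual skeleton out of the way (\cite{Sta}).

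\begin{prop}\label{engulf}
Let $W\subset V$ be admissible and let $K\subset V$ be compact. Then $W$ extends to an admissible domain containing $K$.
\end{prop}
\begin{proof}
Extend the smooth structure of $W$ to $V$. Choose a compact smooth submanifold $D$ with $W\cup K\subset\Int D$, and add to it any bounded components of its complement. Every component of $D\setminus\Int W$ meets $\partial D$, so $D$ is obtained from $W$ without 4-handles. Let $A\subset D$ consist of $W$, a collar and the handles of index at most two.

Set $\Omega=V\setminus A$, and let $\Delta\subset\Omega$ be the union of the open core discs of the 3-handles. Every point of $\Omega\setminus\Delta$ can be pushed out of $D$ along the cocore direction. In particular, neither $\Omega\setminus\Delta$ nor $\Omega$ has a bounded component.

\smallskip
\noindent\emph{Step 1: The 2-handles.}
Let $A^+$ be $A$ with an outer collar. By Corollary \ref{two} there is an admissible extension $W_1$ of $W$ with $A\subset\Int W_1$ and $W_1\subset\Int A^+$. Put $C=V\setminus\Int W_1$ and smooth it compatibly with $W_1$. We have inclusions
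\[ V\setminus A^+\subset C\subset\Omega, \]
whose composite is a homotopy equivalence. Every component of $C$ is unbounded and so meets $V\setminus A^+$. Hence the inclusion $C\to\Omega$ is bijective on components and surjective on their fundamental groups.

\smallskip
\noindent\emph{Step 2: Choosing a hypersurface.}
Consider maps $\psi\colon C\to\Omega$ that are homotopic to the inclusion by a compactly supported homotopy, and that are smooth near $\psi^{-1}(\Delta)$ and transverse to $\Delta$. Here $\Omega$ keeps its original smooth structure. Since $\Delta\cap C$ is compact, such maps exist, and $P=\psi^{-1}(\Delta)$ is a compact, two-sided, properly embedded hypersurface. Choose $\psi$ so that $P$ has as few components as possible. We claim that $C\setminus P$ has no bounded component.

Suppose that $x$ lies in a bounded component. Join $\psi(x)$ by a path in $\Omega\setminus\Delta$ to a point $y\in C$, so far out that $\psi(y)=y$ and $y$ is not in this component. By Step 1 this path is homotopic relative to its ends to $\psi\circ\gamma$, for some path $\gamma$ in $C$ from $x$ to $y$. Take $\gamma$ transverse to $P$ and with as few intersections as possible. There is at least one.

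The preimage of $\Delta$ in the universal cover of the relevant component of $\Omega$ has a dual tree, in which $\psi\circ\gamma$ describes a closed edge path. This path must backtrack. So there is a subarc $\tau$ of $\gamma$, between consecutive intersections with $P$, such that $\psi\circ\tau$ is homotopic relative to its ends into a component of $\Delta$. As the components of $\Delta$ are contractible, the homotopy can be taken in $\Omega$ cut open along $\Delta$.

If the ends of $\tau$ lie on the same component of $P$, replace $\tau$ by a path in that component and push it off. This preserves the homotopy class of $\psi\circ\gamma$ and removes two intersections. Otherwise make $\tau$ embedded, and deform $\psi$ near $\tau$ by using the homotopy to push $\psi\circ\tau$ through $\Delta$. This joins two components of $P$ by a tube along $\tau$. Both outcomes contradict minimality, which proves the claim.

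\smallskip
\noindent\emph{Step 3: The walls.}
Apply Proposition \ref{wall} to $W_1$ and $P$, and call the result $W_2$. Let $K'\subset V$ be a compact set containing in its interior $D$, $W_2$, $P\times[-1,1]$ and all the non-constant tracks of the homotopy from the inclusion to $\psi$. We claim that any path $a$ in $V\setminus W_2$ with ends outside $K'$ can be homotoped off $D$, by a homotopy in $\Omega$ that only moves points within $K'$.

Indeed, each time $a$ enters $P\times(-1,1)$ it leaves on the same side. So we can push it off $P$ within $P\times[-1,1]\subset C$, obtaining a path $a'$. This is homotopic in $\Omega$ to $\psi\circ a'$, which misses $\Delta$ and can therefore be pushed out of $D$.

\smallskip
\noindent\emph{Step 4: Moving the cocores.}
Extend the smooth structure of $W_2$ to $V$. Choose a compact smooth submanifold $D'$ with $K'\subset\Int D'$, whose complement has no bounded component. As before, $D'$ is obtained from $W_2$ without 4-handles. The cocores of its 3-handles are disjoint arcs $a_1,\dots,a_m$ in $D'\setminus W_2$ with ends on $\partial D'$.

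By Step 3 these arcs can be homotoped off $D$ within $D'\setminus W$, relative to a neighbourhood of their ends. In a 4-manifold a generic homotopy of a family of arcs is an isotopy. So there is an ambient isotopy, with compact support in $\Int D'\setminus W$, whose final map $\varphi$ satisfies $\varphi(a_i)\cap D=\emptyset$ for all $i$.

Let $A'$ be the complement in $D'$ of thin open tubular neighbourhoods of the $a_i$. Then $\varphi^{-1}(D)\subset\Int A'$. Moreover $A'$ is obtained from $W_2$ by attaching a collar and handles of index at most two, and its complement has no bounded component. By Corollary \ref{two} there is an admissible extension $W_3$ of $W_2$ that contains $\varphi^{-1}(D)$. Since $\varphi$ is isotopic to the identity and is the identity near $W$, the domain $\varphi(W_3)$ with the transported structures is admissible and extends $W$. It contains $D$ and hence $K$.
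\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Exhaust $V$ by compact sets, and apply Proposition \ref{engulf} to each in turn, starting from the empty domain. After each application enlarge the domain by a collar that is a piece of length one of the symplectisation of its boundary. This exhausts $V$ by admissible domains, each extending the one before. Their smooth structures and 1-forms fit together on $V$, and the collars make the Liouville field complete.
\end{proof}

\noindent The proof shows that the Liouville structure can be chosen to induce any given $\spinc$-structure on all compact subsets.

\begin{rem}\label{sharp}
The standard smooth $S^3\times\R$ carries no Liouville structure. Otherwise take a connected Liouville domain containing $S^3\times\{0\}$ in its interior, and close up each boundary component by a symplectic cap with $b_2^+>0$ (\cite{EtH}). The result is a symplectic manifold that splits smoothly into two summands with $b_2^+>0$, contradicting \cite{Tau}.

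Nor is $S^3\times\R$ homeomorphic to the completion of a Liouville domain. By the Poincar\'e conjecture the boundary would consist of two spheres. Their contact structures would be tight and hence standard, and this is excluded by \cite{McD}.
\end{rem}

\begin{cor}\label{embed}
Every compact oriented topological 4-manifold with non-empty boundary embeds topologically in an exact filling of a connected contact 3-manifold.
\end{cor}
\begin{proof}
Add an open collar, apply Theorem \ref{main}, and take a large Liouville domain. Then join its boundary components by Weinstein 1-handles.
\end{proof}

\noindent This fails for Stein fillings. The fundamental group of a Stein filling is carried by its boundary, so it cannot contain a punctured closed 4-manifold that is not simply connected.

\begin{proof}[Proof of Corollary \ref{closed}]
Let $B^4\subset N$ be a coordinate ball and apply Theorem \ref{main} to the complement of its centre. We obtain a connected Liouville domain $W\subset N$ containing $N\setminus\Int B^4$ in its interior. Each component $Y_i$ of $\partial W$ has a simply connected symplectic cap by \cite{EMM}. Gluing these to $W$ gives a closed symplectic manifold, homeomorphic to $N\#Q$. Here $Q$ consists of the caps together with the connected submanifold $W_0\subset S^4=B^4\cup D^4$ given by $W_0=(W\cap B^4)\cup D^4$.

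Each $Y_i$ separates $S^4$, so $S^4$ is obtained from $W_0$ by gluing one connected piece to each $Y_i$. By van Kampen's theorem $\pi_1(Q)$ is the quotient of $\pi_1(W_0)$ by the normal closure of the groups $\pi_1(Y_i)$. This is also a quotient of $\pi_1(S^4)$, so $Q$ is simply connected.

If $N$ is smooth, apply this to $N\#\CP^2\#\overline{\CP}{}^2$ and absorb the two extra summands into $Q$. The intersection form of $Q$ is then odd and indefinite, and hence diagonal. Its Kirby--Siebenmann invariant vanishes, because those of $N$ and $N\#Q$ do. By Freedman's classification, \cite{Fr} the manifold $Q$ is homeomorphic to $a\CP^2\#b\overline{\CP}{}^2$.
\end{proof}

Our walls may introduce new homology, which is only removed at later stages of the exhaustion. Thus Corollary \ref{embed} gives no control over the homotopy type of the filling. Remark \ref{sharp} shows that the homeomorphism type of a Liouville domain cannot be prescribed, which leaves the following.

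\begin{qu}
Is every compact oriented 4-manifold with non-empty boundary homotopy equivalent to a 4-dimensional Liouville domain?
\end{qu}

\end{document}
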